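\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Confdim}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}

\begin{document}
\title{Quasi-isometric rigidity holds below conformal dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quasisymmetric homeomorphisms of a compact, linearly and annularly connected metric space of conformal dimension less than two are uniformly quasi-M\"obius. This solves the quasi-isometric rigidity problem for one-ended hyperbolic groups in this range of dimensions. Unless such a group is virtually a surface group or splits over a two-ended subgroup, it acts geometrically on a graph whose quasi-isometries all lie at bounded distance from automorphisms. We also show that a generic group with $m$ generators and $n$ relators has conformal dimension less than two if $m\ge n+2$. In particular, generic one-relator groups with at least three generators are rigid in this sense.
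\end{abstract}

\section{Introduction}

This paper relates two features of a hyperbolic group: the rigidity of its quasi-isometries and the conformal dimension of its boundary. We first describe them informally.

Real hyperbolic space has many quasi-isometries, since every quasiconformal homeomorphism of its sphere at infinity extends to one. Pansu discovered that quaternionic hyperbolic spaces behave in the opposite way: each of their quasi-isometries is a bounded perturbation of an isometry \cite{Pan}. Let us call a hyperbolic group \emph{rigid} if it acts geometrically on a proper geodesic space with this property. Rigidity can be seen on the boundary. A quasi-isometry induces a quasisymmetric homeomorphism there, whose distortion a priori depends on the map. For a rigid group, a single function controls the distortion of cross-ratios by all these homeomorphisms.

There are two classical sources of non-rigidity. One is a geometric action on a real or complex hyperbolic space, and the other is a splitting over a virtually cyclic subgroup. Deciding which of the remaining hyperbolic groups are rigid is a long-standing problem; see \cite{Kle} and \cite[Chapter 25]{DK} for this circle of questions. To our knowledge it has been open even for generic presentations.

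The conformal dimension of a space is the infimum of the dimensions of its quasisymmetric images. Applied to the boundary, it is a quasi-isometry invariant of a hyperbolic group. We solve the rigidity problem for one-ended groups whenever this invariant is less than two (Theorem \ref{t:main} and Corollary \ref{c:groups}).
\begin{quote}
\emph{A one-ended hyperbolic group whose boundary has conformal dimension less than two is rigid if and only if it is not virtually a surface group and does not split over a two-ended subgroup.}
\end{quote}

The boundary of such a rigid group is a Sierpi\'nski carpet or a Menger curve \cite{KK}. The carpet case was known: Ha\"issinsky proved that the group is then virtually Kleinian \cite{Hai}, and the rigidity of round carpets due to Bonk, Kleiner and Merenkov applies \cite{BKM}. That argument depends on planarity. For Menger boundaries, the closest results are the rigidity theorems for Fuchsian buildings of Bourdon and Pajot \cite{BP} and Xie \cite{Xie}. They have no restriction on the dimension, but they use a Loewner metric on the boundary. Kleiner \cite{Kle} describes how Cheeger's differentiable structure \cite{Che} leads to rigidity for general Loewner boundaries. Such metrics are hard to find, and the proposed route to them through the combinatorial Loewner property \cite{Kle,BoK13} fails for self-similar spaces in general \cite{AE24,AE26}. We assume no form of the Loewner property.

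Our starting point is the work of Murugan \cite{Mur}; see also \cite{EM}. Under Gaussian heat kernel bounds, he uses a comparison between energy densities and pointwise Lipschitz constants to identify the rank of the energy measures with the dimension of Cheeger's cotangent space. The rank is therefore at most the Hausdorff dimension. Below dimension two, this means that any two functions are infinitesimally dependent. A one-dimensional cotangent space leaves a map no room to be eccentric, a mechanism that is already present in \cite{BP,Kle}.

Our spaces come with no Dirichlet form or differentiable structure, so we use the idea of \cite{Mur} in place of its theorems. Lemma \ref{l:rank} is a form of the rank bound at a finite scale, for the pair consisting of a given function and a distance function. It leads to a comparison between two energies (Proposition \ref{p:compare}). The first counts disjoint balls on which the function oscillates. The second counts connected components of its thickened level sets and does not involve the metric at all. The comparison holds as soon as the first energy is finite. We use quasisymmetry only to check this finiteness, so the distortion of the map does not enter the final estimate.

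The dimension hypothesis holds for many generic groups. Mackay proved that a random group with $m$ generators and $n$ long relators has conformal dimension $2+o(1)$ \cite{Mac16}. By refining his construction, we show that the dimension is strictly less than two when $m\ge n+2$ (Theorem \ref{t:generic}). These groups are therefore rigid. We do not determine their quasi-isometry groups; see Question \ref{q:discrete}.

Section \ref{s:setting} collects definitions and the facts we need about hyperbolic groups. Section \ref{s:results} contains the main theorem and its proof. We treat generic groups in \S\ref{ss:generic}, give further examples in \S\ref{ss:examples}, and list open questions in \S\ref{ss:questions}.

\section{Setting and Preliminaries}\label{s:setting}

\subsection{Quasisymmetric and quasi-M\"obius maps}

The letters $X$ and $Y$ denote compact connected metric spaces with more than one point, and $d$ denotes either metric. A ball $B=B(x,r)$ is open and has a specified center and radius. We write
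\[
2B=B(x,2r),\quad A(x,r,R)=\{y: r\le d(x,y)\le R\},\quad \osc_B f=\sup_Bf-\inf_Bf.
\]
A set is \emph{$\rho$-separated} if its distinct points are at distance at least $\rho$. A \emph{continuum} is a compact connected set. For a quadruple $\mathbf x=(x_1,\dots,x_4)$ of distinct points, put
\[
[\mathbf x]=\frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)},\qquad
\langle\mathbf x\rangle=\frac{d(x_1,x_3)\wedge d(x_2,x_4)}{d(x_1,x_4)\wedge d(x_2,x_3)}.
\]
The second quantity comes from \cite[\S2]{BK02}. The triangle inequality gives $3[\mathbf x]\ge\langle\mathbf x\rangle\wedge\langle\mathbf x\rangle^2$, and interchanging $x_1$ and $x_2$ inverts both quantities. Hence each of them is small if and only if the other is, with universal bounds.

\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $\phi:X\to Y$ is \textbf{$\eta$-quasisymmetric} if
\[
\frac{d(\phi(x),\phi(y))}{d(\phi(x),\phi(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)\quad\text{whenever } x\ne z.
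\]
It is a \emph{quasisymmetry} if this holds for some $\eta$. It is \textbf{$\eta$-quasi-M\"obius} if $[\phi(\mathbf x)]\le\eta([\mathbf x])$ for all $\mathbf x$. A family of maps is \emph{uniformly quasi-M\"obius} if one $\eta$ serves for all its members.
\end{definition}

A homeomorphism between bounded spaces is a quasisymmetry if and only if it is $\eta$-quasi-M\"obius for some $\eta$ \cite{Vai}.

\subsection{Conformal dimension and connectivity}

\begin{definition}
The space $X$ satisfies $\operatorname{Dim}(s)$ with constant $C_0$ if, for all $0<\rho\le r$, every $\rho$-separated subset of a ball of radius $r$ has at most $C_0(r/\rho)^s$ points. The \textbf{conformal dimension} $\Cdim(X)$ is the infimum of those $s$ for which some quasisymmetric image of $X$ satisfies $\operatorname{Dim}(s)$.
\end{definition}

Since $X$ is connected, this is the usual Ahlfors regular conformal dimension \cite[Chapter 14]{Hei}. It is at least the topological dimension.

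\begin{definition}
Let $\lambda\ge1$. The space $X$ is \textbf{linearly connected} with constant $\lambda$ if any $x,y\in X$ lie in a continuum of diameter at most $\lambda d(x,y)$. It is \textbf{annularly connected} with constant $\lambda$ if, for all $x\in X$ and $r>0$, any two points of $A(x,r,2r)$ lie in a continuum contained in $A(x,r/\lambda,2\lambda r)$.

We call $X$ \emph{normalized}, with data $(s,C_0,\lambda)$, if $1<s<2$, all balls of $X$ are connected, $X$ satisfies $\operatorname{Dim}(s)$ with constant $C_0$, and $X$ is annularly connected with constant $\lambda$.
\end{definition}

\begin{lem}\label{l:normal}
Let $X$ be annularly connected with constant $\lambda$.
\begin{enumerate}[(i)]
\item For all $x\in X$ and $r>0$, the set $\{d(x,\cdot)\ge r\}$ lies in a connected subset of $\{d(x,\cdot)\ge r/\lambda\}$.
\item If $X$ is also linearly connected and $\Cdim(X)<2$, then $X$ is quasisymmetric to a normalized space.
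\end{enumerate}
\end{lem}
\begin{proof}
Let $J$ be a continuum containing $x$. By the boundary bumping theorem, each component of $J\cap\{d(x,\cdot)\ge r\}$ meets the sphere $\{d(x,\cdot)=r\}$. Any two points of that sphere can be joined in $A(x,r/\lambda,2\lambda r)$. Taking $J=X$ proves (i).

For (ii), take for $J$ the continua given by linear connectivity. We find that for every $K$ there is $K'$ such that any two points of $A(x,r,Kr)$ lie in a continuum in $A(x,r/K',K'r)$. Quasisymmetries preserve this property and linear connectivity, directly from the definition. So we may assume that $X$ satisfies $\operatorname{Dim}(s)$ with $1<s<2$.

Let $d'(x,y)$ be the infimum of the diameters of continua containing $x$ and $y$. This metric is bi-Lipschitz equivalent to $d$. If $d'(x,y)<r$, then $x$ and $y$ lie in a continuum of $d$-diameter less than $r$, and this continuum is contained in $B_{d'}(x,r)$. Thus $d'$-balls are connected.
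\end{proof}

\subsection{Boundaries of hyperbolic groups}

An action is \emph{geometric} if it is isometric, properly discontinuous and cocompact. Let $G$ be a non-elementary hyperbolic group, and give $\partial G$ a visual metric. We use the following standard facts \cite{Bow99,DK,Pau}.

Quasi-isometries induce quasisymmetries of boundaries, and two quasi-isometries with the same boundary map are at bounded distance. The isometries of a hyperbolic graph induce a uniformly quasi-M\"obius family. The action of $G$ on the space of distinct triples in $\partial G$ is properly discontinuous and cocompact. Finally, if $g_k\in G$ tends to $\xi\in\partial G$, then a subsequence of the maps $g_k$ converges to $\xi$ locally uniformly on the complement of one point.

\begin{theorem}\label{t:known}
Let $G$ be a one-ended hyperbolic group.
\begin{enumerate}[(i)]
\item \textup{(\cite{BK05})} The boundary $\partial G$ is linearly connected.
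\item \textup{(\cite{Bow98})} It has no local cut points if and only if $G$ is not virtually a surface group and does not split over a two-ended subgroup.
\item \textup{(\cite[proof of Corollary 1.2]{Mac10})} If it has no local cut points, then it is annularly connected.
\item \textup{(\cite[Theorem 3.8]{BoK15})} For $p\ge1$, consider the functions $u:G\to\bR$ that extend continuously to $G\cup\partial G$ and whose differences along the edges of a Cayley graph are $p$-summable. Then $\Cdim(\partial G)$ is the infimum of those $p$ for which these functions separate the points of $\partial G$.
\end{enumerate}
\end{theorem}

\section{Comparing metric and topological variations}\label{s:results}

Our main theorem requires no group action or self-similarity.

\begin{theorem}\label{t:main}
Let $X$ be linearly and annularly connected, with $\Cdim(X)<2$. Then the group of all quasisymmetries of $X$ is uniformly quasi-M\"obius.

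More precisely, if $X$ and $Y$ are normalized with data $(s,C_0,\lambda)$, then every quasisymmetry $X\to Y$ is $\eta$-quasi-M\"obius, where $\eta$ depends only on the data.
\end{theorem}

We first derive the consequence for groups.

\begin{cor}\label{c:groups}
Let $G$ be a one-ended hyperbolic group with $\Cdim(\partial G)<2$. The following are equivalent.
\begin{enumerate}[(a)]
\item $G$ is not virtually a surface group and does not split over a two-ended subgroup.
\item The group of quasisymmetries of $\partial G$ is uniformly quasi-M\"obius.
\item $G$ acts geometrically on a connected, locally finite graph $\sG$ such that every quasi-isometry of $\sG$ is at bounded distance from an automorphism.
\end{enumerate}
In this case $\sG$ can be chosen so that every finitely generated group quasi-isometric to $G$ acts geometrically on it.
\end{cor}
\begin{proof}
Write $X=\partial G$. Theorems \ref{t:known} and \ref{t:main} show that (a) implies (b). Condition (c) implies (b) because isometries act as a uniformly quasi-M\"obius family. The same is true if $\sG$ is replaced by any proper geodesic space.

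\emph{(b) implies (a).} If $G$ is virtually a surface group, then $X$ is quasisymmetric to the circle $\bR\cup\{\infty\}$. The maps $x\mapsto x^{2k+1}$ then violate (b).

Suppose that $G$ splits over a two-ended subgroup, and let $c$ be an element of infinite order in that subgroup. Some neighborhood $Z$ of $\langle c\rangle$ in the Cayley graph has two complementary components $U,U'$ that contain points arbitrarily far from $Z$. Since $G$ is one-ended, each of them is attached to $Z$ by infinitely many edges. These edges fall into finitely many $\langle c\rangle$-orbits. After replacing $c$ by a power, we therefore have $cU=U$ and $cU'=U'$. It follows that $U$ and $U'$ have limit points $\xi$ and $\xi'$ different from the fixed points $c^{\pm\infty}$.

The element $c^k$ moves points near $Z$ a bounded distance. So the bijection equal to $c^k$ on $U$ and to the identity elsewhere is a quasi-isometry. Its boundary map fixes $c^{+\infty}$, $c^{-\infty}$ and $\xi'$, and sends $\xi$ to $c^k\xi$. As $c^k\xi\to c^{+\infty}$, this contradicts (b).

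\emph{(a) and (b) imply (c).} Let $L$ be the group of quasisymmetries of $X$, with the topology of uniform convergence. A sequence of $\eta$-quasi-M\"obius homeomorphisms that keeps a triple uniformly separated subconverges to an $\eta$-quasi-M\"obius homeomorphism \cite{Vai}. Hence $L$ is locally compact and acts properly on distinct triples. Any finitely generated group quasi-isometric to $G$ acts on $X$ by quasisymmetries, and its action on triples is properly discontinuous and cocompact. It therefore maps to $L$ with finite kernel and discrete cocompact image. In particular, $L$ is compactly generated.

A classical argument shows that $L$ is totally disconnected. For a continuous map $u:X\to\bS^1$, the elements $\phi\in L$ such that $u\circ\phi$ is homotopic to $u$ form an open subgroup $L_u$. Given $\phi\ne\mathrm{id}$, choose a nonempty connected open set $O$ disjoint from $\phi(O)$. Since $X$ is locally connected and has no local cut points, $O$ contains two different arcs with the same endpoints. Hence it contains a simple closed curve $J$. The topological dimension of $X$ is one, so maps from closed subsets of $X$ to $\bS^1$ extend to $X$ \cite[Chapter VI]{HW}. Choose $u$ to be a homeomorphism on $J$ and constant on $\phi(J)$. Then $\phi\notin L_u$. Thus the open subgroups of $L$ have trivial intersection.

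A compactly generated, totally disconnected, locally compact group acts vertex-transitively, with compact open stabilizers, on a connected locally finite graph \cite[\S2.E]{CH}. Let $\sG$ be such a graph for $L$. All the groups considered above act geometrically on $\sG$, and the action of $G$ identifies $\partial\sG$ with $X$.

It remains to check that the automorphism of $\sG$ defined by $\phi\in L$ has boundary map $\phi$. Let $g_k\in G$ tend to $\xi\in X$, and let $\zeta$ be the image of $\xi$ under that boundary map. Write $\phi g_k=h_k\kappa_k$, with $h_k\in G$ and $\kappa_k$ in a compact subset of $L$. Then $h_k\to\zeta$. Along a subsequence, $\kappa_k$ converges, and $g_k$ and $h_k$ converge to $\xi$ and $\zeta$ locally uniformly off one point each. Evaluating $\phi g_k=h_k\kappa_k$ at a non-exceptional point gives $\phi(\xi)=\zeta$. Every quasi-isometry of $\sG$ thus has the same boundary map as some automorphism, which proves (c).
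\end{proof}

The proof of Theorem \ref{t:main} compares the following two quantities.

\begin{definition}
Let $X$ be normalized with data $(s,C_0,\lambda)$. Let $f:X\to\bR$ be continuous and let $t>0$.
\begin{enumerate}[(i)]
\item $P(f,t)$ is the largest number of balls $B_i$ such that $\osc_{B_i}f\ge t$ and the balls $2B_i$ are pairwise disjoint.
\item A \emph{$t$-cell} of $f$ is a pair $(a,\Omega)$, where $a\in t\mathbb Z$, $\min f<a<\max f$, and $\Omega$ is a connected component of $\{|f-a|<t\}$ on which $f$ takes the value $a$. We say that the cell lies in a set if $\Omega$ does. The number of $t$-cells is $N(f,t)$.
\end{enumerate}
The \textbf{metric variation} and the \textbf{topological variation} of $f$ are
\[
V(f)=\sup_{t>0}t^sP(f,t),\qquad T(f)=\sup_{t>0}t^sN(f,t).
\]
\end{definition}

\begin{remark}
\begin{enumerate}[(a)]
\item The number $P(f,t)$ is finite, by uniform continuity and compactness. The quantity $T$ is unchanged by composition with any homeomorphism.
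\item Both constructions have precedents. Sums of oscillations over disjoint balls define Mal\'y's variation \cite{Mal}. Counting components of level sets goes back to Banach and Kronrod \cite{Kro}. Components of preimages of intervals are the basis of the Lipschitz light maps of Cheeger and Kleiner \cite{CK}.
\end{enumerate}
\end{remark}

Until the end of the proof of Theorem \ref{t:main}, $X$ and $Y$ are normalized with data $(s,C_0,\lambda)$. The constants $C,C_1,C_2,C_3$ depend only on the data.

The next lemma is our substitute for the bound on rank by dimension. If the thickened level sets of $f$ cross an annulus, then $f$ and the distance to the center behave like two independent coordinates. The lemma shows that this forces $f$ to oscillate on many balls.

\begin{lem}\label{l:rank}
Let $f:X\to\bR$ be continuous, $t>0$ and $M\in\bN$. Let $B$ be a ball with $\osc_Bf\ge4Mt$, and suppose that no $t$-cell lies in $2B$. Let $P_B$ be the largest number of balls with oscillation at least $t$ whose doubles are pairwise disjoint and contained in $2B$. Then
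\[
M\le C_1\bigl(1+P_B^{\,1-1/s}\bigr).
\]
\end{lem}
\begin{proof}
Write $B=B(x_0,r)$ and $\psi=d(x_0,\cdot)$. Since $B$ is connected, $f(B)$ is an interval. Its interior contains $M$ distinct multiples $a_1,\dots,a_M$ of $3t$. Choose cells $(a_j,\Omega_j)$ such that $\Omega_j$ meets $B$. Each $\Omega_j$ is connected and leaves $2B$, so
\begin{equation}\label{e:cross}
\psi(\Omega_j)\supset[r,3r/2].
\end{equation}

Let $Z=\{\psi\le3r/2\}$. For $k\ge2$, let $\sB_k$ be the family of balls of radius $2^{-k}r$ centered at the points of a maximal $2^{-k}r$-separated subset of $Z$. These balls cover $Z$, and their doubles lie in $2B$. Call a ball \emph{active} if $f$ has oscillation at least $t$ on it, and let $b_k$ be the number of active balls in $\sB_k$.

By $\operatorname{Dim}(s)$, the family $\sB_k$ has at most $C2^{ks}$ members, and each double meets at most $C$ other doubles. A fixed proportion of the active balls therefore have pairwise disjoint doubles. Hence
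\begin{equation}\label{e:active}
b_k\le C\min\{2^{ks},P_B\}.
\end{equation}
By uniform continuity, $b_k=0$ for large $k$.

Let $\sC$ consist of the inactive balls of $\sB_2$ and, for each $k\ge2$, the inactive balls of $\sB_{k+1}$ that meet an active ball of $\sB_k$. This finite family covers $Z$. Indeed, given $z\in Z$, take the least $k$ for which $z$ lies in an inactive ball of $\sB_k$; that ball belongs to $\sC$. Each ball of $\sB_k$ meets at most $C$ balls of $\sB_{k+1}$. Writing $r(B')$ for the radius of $B'$, we obtain from \eqref{e:active} that
\begin{equation}\label{e:radii}
\sum_{B'\in\sC}r(B')\le Cr\Bigl(1+\sum_{k\ge2}2^{-k}\min\{2^{ks},P_B\}\Bigr)\le Cr\bigl(1+P_B^{\,1-1/s}\bigr).
\end{equation}
For the last step, split the sum where $2^{ks}$ passes $P_B$ and use $s>1$.

The values of $f$ on two different sets $\Omega_j$ differ by more than $t$. So each ball of $\sC$ meets at most one of these sets. Moreover, $\psi(B')$ lies in an interval of length $2r(B')$. By \eqref{e:cross}, it follows that $Mr/2\le2\sum_{B'\in\sC}r(B')$. Together with \eqref{e:radii}, this proves the lemma.
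\end{proof}

The hypothesis $s<2$ enters in the following comparison.

\begin{prop}\label{p:compare}
If $f:X\to\bR$ is continuous and $V(f)<\infty$, then $V(f)\le C_2T(f)$.
\end{prop}
\begin{proof}
Since $s<2$, we have $s/(s-1)>s$. Fix an integer $M>C_1$, depending only on the data, such that
\[
(M/C_1-1)^{s/(s-1)}\ge2(4M)^s.
\]
Let $t>0$ and take a family of balls $B_i$ realizing $P(f,4Mt)$. The sets $2B_i$ are disjoint, so at most $N(f,t)$ of them contain a $t$-cell. By Lemma \ref{l:rank}, each of the others contains the pairwise disjoint doubles of at least $2(4M)^s$ balls with oscillation at least $t$. Therefore
\[
P(f,4Mt)\le N(f,t)+\frac{P(f,t)}{2(4M)^s}.
\]
Multiplying by $(4Mt)^s$ and taking the supremum over $t$ gives
\[
V(f)\le(4M)^sT(f)+\tfrac12V(f).
\]
The last term is finite and can be absorbed.
\end{proof}

We apply this to the pullback of a cutoff function. The resulting bound does not depend on the quasisymmetry.

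\begin{prop}\label{p:cutoff}
Let $\phi:X\to Y$ be a quasisymmetry, $y\in Y$ and $R>0$. Put $g=\bigl(R^{-1}d(y,\cdot)-1\bigr)^+\wedge1$. Then $V(g\circ\phi)\le C_3$.
\end{prop}
\begin{proof}
Let $f=g\circ\phi$. Both $P(f,t)$ and $N(f,t)$ vanish for $t>1$, so let $t\le1$.

For each $t$-cell $(a,\Omega)$ of $g$, choose $z\in\Omega$ with $g(z)=a$. Since $a<1$, we have $z\in B(y,2R)$. The function $g$ is $R^{-1}$-Lipschitz and $B(z,tR)$ is connected, so $B(z,tR)\subset\Omega$. Points chosen for different cells at the same level are thus at distance at least $tR$. The Lipschitz bound gives the same conclusion for different levels. Hence $N(g,t)\le C_0(2/t)^s$, and
\begin{equation}\label{e:top}
T(f)=T(g)\le2^sC_0.
\end{equation}

We now check that $V(f)$ is finite. Let $\phi$ be $\eta_\phi$-quasisymmetric and put $H=1\vee\eta_\phi(2)$. Take balls $B_i$, of radii $r_i$, realizing $P(f,t)$. Choose $w_i,w_i'\in B_i$ with $f(w_i)<1$ and $|f(w_i)-f(w_i')|\ge t/3$. Then $\phi(w_i)\in B(y,2R)$ and $d(\phi(w_i),\phi(w_i'))\ge tR/3$. For $j\ne i$ we have $w_j\notin2B_i$, so
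\[
d(w_i,w_i')\le2r_i\le2d(w_i,w_j).
\]
By quasisymmetry, the points $\phi(w_i)$ are $tR/(3H)$-separated. Thus $V(f)\le C_0(6H)^s<\infty$. Proposition \ref{p:compare} and \eqref{e:top} now give $V(f)\le2^sC_0C_2$.
\end{proof}

Annular connectivity turns a bound on the variation into a lower bound on distances.

\begin{lem}\label{l:separate}
There is $c>0$, depending only on the data, with the following property. Let $E,F\subset X$ be connected sets of diameter at least $D$. If a continuous function $f$ satisfies $f|_E=0$, $f|_F=1$ and $V(f)\le C_3$, then $\dist(E,F)\ge cD$.
\end{lem}
\begin{proof}
Let $x\in E$, $x'\in F$ and $\rho=d(x,x')$. If $\rho\le r\le D/3$, then both $E$ and $F$ meet the sphere of radius $r$ about $x$. So some continuum $J\subset A(x,r/\lambda,2\lambda r)$ meets both sets, and $f(J)\supset[0,1]$.

Cover $J$ by at most $K=C_0(12\lambda^2)^s$ balls of radius $r/(4\lambda)$ centered in $J$. On one of them $f$ has oscillation at least $1/K$. The double of this ball lies in $A(x,r/(2\lambda),3\lambda r)$. For the radii $r_j=(7\lambda^2)^j\rho$, $j\ge0$, these annuli are pairwise disjoint. Hence at most $P(f,1/K)\le C_3K^s$ of the radii $r_j$ are at most $D/3$. This gives $(7\lambda^2)^{C_3K^s}\rho\ge D/3$.
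\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Conjugation by a fixed quasisymmetry preserves uniformly quasi-M\"obius families. By Lemma \ref{l:normal}(ii), it is therefore enough to prove the second assertion.

Let $\phi:X\to Y$ be a quasisymmetry, let $\mathbf x$ be a quadruple of distinct points, and put $\mathbf y=\phi(\mathbf x)$. We claim that for every integer $k>C_0$,
\begin{equation}\label{e:claim}
\langle\mathbf y\rangle\le(4\lambda)^{-k-2}\quad\Longrightarrow\quad\langle\mathbf x\rangle\le\frac2c\Bigl(\frac{C_0}k\Bigr)^{1/s}.
\end{equation}
After replacing $\mathbf x$ by $(x_2,x_1,x_4,x_3)$ if necessary, we may assume that $r:=d(y_1,y_3)\le d(y_2,y_4)$. Put $R_j=(4\lambda)^jr$. The hypothesis of \eqref{e:claim} implies that $y_2$ and $y_4$ are at distance at least $R_{k+1}$ from $y_1$. Write
\[
D=d(x_1,x_3)\wedge d(x_2,x_4),\qquad D'=d(x_1,x_4)\wedge d(x_2,x_3).
\]

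For $1\le j\le k$, the connected set $E_j=B(y_1,R_j)$ contains $y_1$ and $y_3$. By Lemma \ref{l:normal}(i), there is a connected set $F_j$ with
\[
\{d(y_1,\cdot)\ge2\lambda R_j\}\subset F_j\subset\{d(y_1,\cdot)\ge2R_j\}.
\]
It contains $y_2$ and $y_4$. Proposition \ref{p:cutoff}, with center $y_1$ and radius $R_j$, and Lemma \ref{l:separate} give
\begin{equation}\label{e:apart}
\dist\bigl(\phi^{-1}(E_j),\phi^{-1}(F_j)\bigr)\ge cD.
\end{equation}

Some ball $B\subset X$ of radius $2D'$ contains one of $x_1,x_3$ and one of $x_2,x_4$. Since $\phi(B)$ is connected, there are points $z_1,\dots,z_k\in B$ with $d(y_1,\phi(z_j))=2\lambda R_j$. For $i<j$ we have $\phi(z_i)\in E_j$ and $\phi(z_j)\in F_j$. By \eqref{e:apart}, these points are $cD$-separated. Hence $k\le C_0\bigl(1\vee 2D'/(cD)\bigr)^s$. As $k>C_0$ and $\langle\mathbf x\rangle=D/D'$, this proves \eqref{e:claim}.

Apply \eqref{e:claim} to both $\phi$ and $\phi^{-1}$. For every $\varepsilon>0$ we obtain $\delta>0$, depending only on $\varepsilon$ and the data, such that if one of $[\mathbf x],[\mathbf y]$ is less than $\delta$, then the other is less than $\varepsilon$. Interchanging $x_1$ and $x_2$ shows also that $[\mathbf x]\le1/\varepsilon$ implies $[\mathbf y]\le1/\delta$. Thus the supremum of $[\mathbf y]$ subject to $[\mathbf x]\le t$, over all $X$, $Y$ and $\phi$ with the given data, is finite for each $t$ and tends to zero with $t$. This nondecreasing function of $t$ is dominated by a homeomorphism $\eta$ of $[0,\infty)$.
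\end{proof}

\subsection{Generic groups}\label{ss:generic}

Fix $m\ge2$ and $n\ge1$. Let $G=\langle s_1,\dots,s_m\mid r_1,\dots,r_n\rangle$, where the $r_i$ are independent and uniformly distributed among cyclically reduced words of length $l$. An event holds \emph{with high probability} if its probability tends to one as $l\to\infty$. With high probability, $G$ is hyperbolic and $\partial G$ is a Menger curve; see \cite[Th\'eor\`eme 4.18]{Cha} and \cite{Mac12}.

\begin{theorem}\label{t:generic}
If $m\ge n+2$, then with high probability $\Cdim(\partial G)<2$ and $G$ satisfies conditions (a)--(c) of Corollary \ref{c:groups}.
\end{theorem}

The second assertion follows from the first, since the Menger curve has no local cut points. To prove the first, we build cocycles by spreading a unit jump from face to face. This method is due to Bourdon and Kleiner \cite{BoK15} and Mackay \cite{Mac16}. We spread the jump over almost the whole face, and we use the second moment of the lengths of overlaps in place of their maximum.

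We need the following standard properties of a $C'(\delta)$ presentation with $\delta\le1/6$, whose relators have length $l$ and are not proper powers \cite[Chapter V]{LS}, \cite{Wis}. The boundary of each $2$-cell of the Cayley complex is an embedded cycle, which we call a \emph{face}. The intersection of distinct faces $R,R'$ is empty or is a path, and its number of edges $|R\cap R'|$ is less than $\delta l$. By Greendlinger's lemma, every nontrivial reduced closed path contains a subpath of a face of length greater than $(1-3\delta)l$.

\begin{lem}\label{l:moment}
For every $\delta\in(0,1/6]$, with high probability the presentation satisfies $C'(\delta)$, no relator is a proper power, and every face $R$ satisfies
\begin{equation}\label{e:moment}
\sum_{R'\ne R}|R\cap R'|^2\le\Bigl(\frac n{m-1}+\delta\Bigr)l^2.
\end{equation}
\end{lem}
\begin{proof}
A \emph{position} is one of the $2nl$ starting places in the cyclic words $r_i^{\pm1}$. For $j\le l/4$, two distinct positions begin the same word of length $j$ with probability at most $C(2m-1)^{-j}$, where $C$ depends only on $m$ and $n$.

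To see this, rotate the relators so that neither subword wraps around. Each relator is a non-backtracking random word conditioned on an event whose probability is bounded below. Expose the letters in order. If the two subwords overlap with opposite orientations, equality is impossible in a reduced word. Otherwise, equality prescribes each letter of the later subword in terms of earlier letters, which gives the bound. A union bound with $j=\lfloor\delta l\rfloor$ now proves the first two assertions.

Fix $i$. Let $Q_j$ count the pairs consisting of a position in $r_i$ and a different position that begin the same word of length $j$. For fixed $j$, the law of large numbers shows that each of the $2m(2m-1)^{j-1}$ reduced words of length $j$ has the same asymptotic frequency. Hence
\[
l^{-2}Q_j\longrightarrow\frac nm(2m-1)^{1-j}\quad\text{in probability.}
\]
The bound above also gives $\mathbb E[l^{-2}Q_j]\le C(2m-1)^{-j}$ for $j\le l/4$. By Markov's inequality, we may therefore sum these limits over $j\le l/4$.

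A path of length $a$ has $(a-j+1)^+$ subpaths of length $j$, and $a^2=a+2\sum_{j\ge2}(a-j+1)^+$. On the small cancellation event, every face $R$ labeled $r_i$ thus satisfies
\[
\sum_{R'\ne R}|R\cap R'|^2=Q_1+2\sum_{2\le j\le l/4}Q_j.
\]
After division by $l^2$, the right side converges in probability to
\[
\frac nm\Bigl(1+\frac2{2m-2}\Bigr)=\frac n{m-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
Since $n<m-1$, we can fix $0<\delta<10^{-3}$ with
\[
\frac n{m-1}+\delta<(1-50\delta)^2.
\]
Assume that $l$ is large, that $\partial G$ is a Menger curve, and that the conclusions of Lemma \ref{l:moment} hold. Put $\Lambda=(1-50\delta)l$. There are finitely many orbits of faces. By \eqref{e:moment} and continuity, there is $p\in(1,2)$ such that
\begin{equation}\label{e:theta}
\Theta:=\max_R\sum_{R'\ne R}\bigl(|R\cap R'|/\Lambda\bigr)^p<1.
\end{equation}
We verify the separation property in Theorem \ref{t:known}(iv) for this $p$.

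\emph{Step 1: galleries.} Orient the edges by the generators, and let $v(e)$ be the initial vertex of $e$. For an edge $e$ of a face $R$, let $W(R,e)$ be the set of edges $e'$ of $R$ for which the distance from $v(e)$ to $v(e')$ along $R$ lies in $[10\delta l,(\frac12-10\delta)l]$. For large $l$, this set has at least $\Lambda$ elements.

Fix an edge $e_0$. A \emph{gallery} of length $k\ge0$ is a sequence $(e_0,R_1,e_1,\dots,R_k,e_k)$ such that $e_{i-1}$ is an edge of $R_i$, $e_i\in W(R_i,e_{i-1})$, and consecutive faces are distinct. Join $v(e_{i-1})$ to $v(e_i)$ by the shorter arc of $R_i$, concatenate these arcs, and cancel backtracks. Fewer than $\delta l$ edges are removed from each end of an arc. We obtain a reduced path $\alpha=\alpha_1\cdots\alpha_k$, where $\alpha_i\subset R_i$ has length between $8\delta l$ and $(\frac12-10\delta)l$.

Consider a subpath $\beta$ of $\alpha$ that lies in a face $R$. If $\beta$ contains at least $\delta l$ edges of some $\alpha_i$, then $R=R_i$. In that case it contains fewer than $\delta l$ edges of each of $\alpha_{i\pm1}$, so its length is at most $(\frac12-8\delta)l$. Otherwise, $\beta$ uses edges of at most two of the arcs and has length less than $2\delta l$.

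A subpath of a geodesic that lies in a face has length at most $l/2$. Let $\gamma$ be a geodesic with the same endpoints as $\alpha$. The reduction of $\alpha\gamma^{-1}$ then contains no subpath of a face longer than $(1-8\delta)l$. By Greendlinger's lemma it is trivial. Thus \emph{$\alpha$ is the unique geodesic from $v(e_0)$ to $v(e_k)$.}

The maximal subpaths of $\alpha$ that lie in a face and have length at least $2\delta l$ recover $R_1,\dots,R_k$ in order. So the last edge of a gallery determines its length and its sequence of faces.

\emph{Step 2: a cocycle.} Orient the faces, and let $\sigma(R,e)=\pm1$ be the incidence number of an edge $e$ of $R$. Give a gallery the weight
\[
\prod_{i=1}^k\frac{-\sigma(R_i,e_{i-1})\,\sigma(R_i,e_i)}{\#W(R_i,e_{i-1})}.
\]
Let $\omega(e)$ be the total weight of the galleries ending at $e$. By Step 1 this sum is finite, and $\omega(e_0)=1$.

For each face $R$ we have $\sum_{e\subset R}\sigma(R,e)\omega(e)=0$. Indeed, consider a gallery that ends at an edge of $R$ and does not have $R$ as its last face. Its contribution is canceled by those of its one-step extensions through $R$. Every gallery with last face $R$ is such an extension in exactly one way. The Cayley complex is simply connected, so $\omega=du$ for some $u:G\to\bR$.

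If the galleries ending at $e$ have faces $R_1,\dots,R_k$ with $k\ge1$, then summing over the intermediate edges gives
\begin{equation}\label{e:weight}
|\omega(e)|\le\frac1\Lambda\prod_{i=1}^{k-1}\frac{|R_i\cap R_{i+1}|}\Lambda\le\frac{(2\delta)^{k-1}}\Lambda.
\end{equation}
At most $nl$ faces contain $e_0$, and each face has $l$ edges. By \eqref{e:theta},
\[
\sum_e|\omega(e)|^p\le1+nl^2\Lambda^{-p}\sum_{k\ge1}\Theta^{k-1}<\infty.
\]

In \eqref{e:weight} we have $d(v(e_0),v(e))\le kl/2$, so $|\omega|$ decays exponentially with the distance from $e_0$. By hyperbolicity, the sum of $|\omega|$ along a geodesic $[x,y]$ tends to zero as the Gromov product of $x$ and $y$ at $v(e_0)$ tends to infinity. Hence $u$ extends continuously to $G\cup\partial G$.

\emph{Step 3: separation of points.} Let $\gamma$ be a geodesic joining distinct points $\xi,\xi'\in\partial G$. If $\gamma$ has a subpath of length at least $10\delta l$ in some face $R$, choose $e_0$ in the middle of that subpath. Otherwise, let $e_0$ be any edge of $\gamma$.

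Suppose that a gallery of length one ends on $\gamma$. By uniqueness of geodesics, its arc $\alpha$ lies in $\gamma$. This arc starts at $v(e_0)$ and has length at least $10\delta l$. So we are in the first case, and $R_1=R$ because these faces share more than $\delta l$ edges. The face $R$ has diameter at most $l/2$, so it contains at most $l/2$ edges of $\gamma$.

For $k\ge2$, galleries of length $k$ can end at no more than $2kl$ edges of $\gamma$. Summing $\omega$ along $\gamma$ and using \eqref{e:weight}, we conclude that
\[
|u(\xi)-u(\xi')|\ge1-\frac l{2\Lambda}-\frac{2l}\Lambda\sum_{k\ge2}k(2\delta)^{k-1}>\frac14.
\]
Theorem \ref{t:known}(iv) gives $\Cdim(\partial G)\le p<2$.
\end{proof}

\begin{remark}
For one relator, the restriction $m\ge3$ in the dimension bound is sharp. When $m=2$ and $n=1$, the first $\ell^2$-Betti number vanishes with high probability \cite{DL}. Every function with square-summable differences then differs from a constant by an element of $\ell^2(G)$. Theorem \ref{t:known}(iv) gives $\Cdim(\partial G)\ge2$.
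\end{remark}

\subsection{Examples}\label{ss:examples}

The first example shows that the dimension threshold in Theorem \ref{t:main} is optimal and that annular connectivity cannot be omitted.

\begin{example}[Spheres]
On $\bS^k=\bR^k\cup\{\infty\}$, the quasisymmetries $x\mapsto|x|^jx$, $j\in\bN$, are not uniformly quasi-M\"obius. The sphere $\bS^2$ is linearly and annularly connected and has conformal dimension two. The circle is linearly connected and has conformal dimension one.
\end{example}

\begin{example}[Coxeter groups]
Let
\[
W=\langle s_1,\dots,s_k\mid s_i^2,\ (s_is_j)^{m_{ij}}\ (i<j)\rangle,
\]
where $k\ge5$ and $4\le M\le m_{ij}<\infty$. This group is hyperbolic and its boundary is a Menger curve; see \cite{KK,HHS}. By \cite[Corollary 8.1]{BoK15},
\[
\Cdim(\partial W)\le1+\frac{\log(k-1)}{\log(2M-5)}.
\]
Hence $W$ is rigid whenever $2M>k+4$. The exponents $m_{ij}$ need not be equal.
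\end{example}

\subsection{Related questions}\label{ss:questions}

For a group satisfying Corollary \ref{c:groups}(a), the quasi-isometry group is totally disconnected and locally compact, and contains the image of $G$ as a uniform lattice. It need not be discrete, as right-angled Fuchsian buildings show \cite{BP}. For generic groups, our argument leaves the following stronger form of rigidity open.

\begin{question}\label{q:discrete}
In the setting of Theorem \ref{t:generic}, is every quasi-isometry of $G$, with high probability, at bounded distance from a left translation?
\end{question}

The dimension bound is used to exclude two independent coordinates. Boundaries of right-angled Fuchsian buildings have analytic dimension one even when their conformal dimension is large, which suggests that a weaker hypothesis may suffice.

\begin{question}
Is every hyperbolic group with Menger curve boundary rigid?
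\end{question}

\end{document}
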